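\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\wS}{\widetilde\Sigma}
\newcommand{\wf}{\widetilde f}
\newcommand{\wg}{\widetilde g}
\newcommand{\wpsi}{\widetilde\psi}

\title[Taut foliations and one prong pseudo-Anosov flows]{Taut foliations and transverse one prong pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every transversely oriented taut foliation of a compact orientable $3$-manifold is transverse to a flow which is pseudo-Anosov, blown up along the boundary, except for at most one one prong orbit. Nothing is assumed about the leaf space, the geometry of the leaves, or the JSJ decomposition. The exceptional orbit cannot be avoided, even in closed hyperbolic manifolds. It disappears in a double cover branched over a transverse knot.
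\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the existence of pseudo-Anosov flows transverse to two dimensional foliations in $3$-manifolds. The model is a fibration over the circle with hyperbolic fiber. If the manifold is atoroidal, the Nielsen-Thurston theory \cite{Th1} makes the monodromy pseudo-Anosov, and the suspension flow is transverse to the fibers. If it is toroidal the same holds in the atoroidal pieces, except that one prong singularities may appear when the boundary circles are collapsed.

Thurston \cite{Th2}, Calegari \cite{Cal1} and Fenley \cite{Fe2} extended this picture to {\em $\R$-covered} foliations, those whose lift to the universal cover has leaf space $\R$. In a closed hyperbolic manifold, a transversely oriented foliation of this type has a transverse pseudo-Anosov flow. The flow is {\em regulating}: each lifted orbit meets each lifted leaf. Fenley \cite{Fe4} then treated the toroidal case. He considers a transversely oriented, $\R$-covered foliation with Gromov hyperbolic leaves in a closed manifold, and an atoroidal piece $P$ of the JSJ decomposition. He proves that $P$ carries a transverse, regulating flow which is a blow up of a one prong pseudo-Anosov flow, and whose regular periodic orbits are dense. The one prongs in his theorem come only from $\partial P$.

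Beyond the $\R$-covered case there are two main results, both in atoroidal manifolds. Calegari \cite{Cal2} treated foliations with one sided branching. Gabai and Mosher \cite{Mos2} treated finite depth foliations. There the flow is only {\em almost} transverse, meaning that it becomes transverse after a dynamic blow up of some singular orbits \cite{Mos1}. Calegari and Thurston conjectured that every taut foliation of a closed hyperbolic manifold has an almost transverse pseudo-Anosov flow \cite{Cal3,Th2}. See \cite{Ma-Zu,La-Ta} for the present state of this problem, and \cite{Zu} for the converse problem of finding a foliation transverse to a given flow, possibly with one prongs.

As far as we know, no construction was available for a general taut foliation, with or without one prongs. The purpose of this article is to give one. We remove from Fenley's existence theorem the hypotheses that the foliation is $\R$-covered, that its leaves are hyperbolic, and that $P$ is atoroidal. The cost is a single orbit.

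\begin{theorem}[Main theorem]\label{thm.main}
Let $P$ be a compact, connected, orientable $3$-manifold whose boundary is a possibly empty union of tori. Let $\cF$ be a transversely oriented taut foliation of $P$. Then $\cF$ is transverse to a flow $\Phi$ which is a blow up of a one prong pseudo-Anosov flow having at most one one prong orbit. The regular periodic orbits of $\Phi$ are dense in $P$.
\end{theorem}

Definitions are in section \ref{sec.background}. When $P$ is closed there is no blow up, and $\Phi$ is a one prong pseudo-Anosov flow in $P$ itself. Tautness is then necessary, since the periodic orbits provide closed transversals to all leaves.

The number of one prong orbits is optimal. The product foliation of a closed surface times a circle shows this at once, but one might hope that the exceptional orbit is only needed in toroidal manifolds. That is false.

\begin{theorem}\label{thm.sharp}
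There is a closed hyperbolic $3$-manifold with a smooth, transversely oriented taut foliation which is not transverse to any pseudo-Anosov flow without one prongs.
\end{theorem}

The obstruction is the one behind Mosher's dynamic blow ups, and we do not claim that the phenomenon is new. On the other hand, the exceptional orbit can always be removed by branching.

\begin{corollary}\label{cor.cover}
Let $\cF$ be a transversely oriented taut foliation of a closed orientable $3$-manifold $M$. There are a knot $K$ transverse to $\cF$ and a double cover of $M$ branched over $K$, in which the lift of $\cF$ is transverse to a pseudo-Anosov flow with no one prongs and with dense periodic orbits.
\end{corollary}

A regulating flow forces the foliation to be $\R$-covered, so this property cannot be part of the Main theorem. In the setting of \cite{Fe4} we do obtain it in the pieces left out there.

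\begin{corollary}\label{cor.regul}
Let $\cF$ be a transversely oriented, $\R$-covered foliation with Gromov hyperbolic leaves in a closed orientable $3$-manifold. Then every piece of the JSJ decomposition, atoroidal or not, carries a transverse, regulating flow which is a blow up of a one prong pseudo-Anosov flow and has dense regular periodic orbits.
\end{corollary}

The atoroidal case of this corollary is Fenley's theorem, which we quote and do not reprove. His flow has no interior one prong and is determined by the geometry of the leaves, whereas ours depends on many choices. We do not settle the conjecture of Calegari and Thurston, in which a dynamic blow up would take the place of our exceptional orbit.

\subsection{Ideas of the proof of the main theorem}

We do not use universal circles. We start with a volume preserving flow transverse to $\cF$ and make three perturbations.

The first one produces a Birkhoff section. We take transverse discs meeting all orbits, turn their boundaries into steep zigzags, and cancel maxima against minima with thin bands. The new boundary is almost tangent to the flow, and a thin vortex makes it a union of closed orbits. This reduces the problem to an area preserving map $f$ of a surface.

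The second one creates a single, very dense periodic orbit $A$ of $f$. We then twist many times along tiny curves, so that the map becomes isotopic relative to $A$ to a pseudo-Anosov homeomorphism $\psi$. The difficulty is that the Nielsen-Thurston theory only provides an isotopy, and a large isotopy destroys transversality to $\cF$. We show that the twisting makes the tiny curves closed geodesics in the flat structure of $\psi$. As $\psi$ is affine, it cannot create unnecessary intersections among them. This forces $\psi$ to be uniformly close to $f$.

The third one changes the return map from $f$ to $\psi$ by small motions along the leaves. The boundary orbits of the section acquire many prongs, because the vortex rotates irrationally. So one prongs occur only along $A$.

\section{Taut foliations and one prong flows}\label{sec.background}

Let $P$ be as in the Main theorem, with a fixed orientation and Riemannian metric. Foliations are transversely oriented and transverse to $\partial P$, with smooth leaves and a continuous tangent plane field. We call $\cF$ {\em taut} if every interior point lies on a smooth closed curve transverse to $\cF$, and every boundary torus has a smooth fibration by circles transverse to $\cF$. For smooth $\cF$ the second condition says that there is no Reeb annulus in $\partial P$. See \cite{Ka-Ro} for the relation with other notions of tautness.

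Flows are continuous, have no fixed points, and are considered up to reparametrization. A flow is {\em transverse} to $\cF$ if the transverse coordinates of foliation charts strictly increase along its orbits. A {\em one prong pseudo-Anosov flow} is a topological pseudo-Anosov flow in a closed manifold, except that singular orbits with one prong are allowed; see \cite{Ba-Fe} and \cite[Definition 4.1]{Fe4}.

Let $\Sigma$ be a compact oriented surface and $A$ a finite set in its interior. Collapse each boundary circle to a point. A homeomorphism $\psi$ is {\em pseudo-Anosov relative to $A$} if it preserves $A$ and is a hyperbolic affine map of a singular flat structure on the collapsed surface. Cone angle $\pi$ is allowed only at $A$ and at the collapsed points, and each boundary circle is the circle of directions at its point. The periodic points of $\psi$ are dense. The stable leaves which start at $\partial\Sigma$ are called {\em separatrices}. They are disjoint, dense, and contain no singularities, and there is at least one at each boundary circle. An orientation preserving mapping class of $\mathrm{int}\,\Sigma-A$ has such a representative when no essential curve is periodic \cite{Th1,Fa-Ma}.

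In each boundary torus of the suspension of $\psi$, choose a fibration by circles transverse to the flow and collapse these circles. This is Fried's blow down \cite{Fr2}, and it yields a one prong pseudo-Anosov flow. The suspended separatrices meet the torus in closed orbits. The number of prongs of the new orbit is the number of times a collapsed circle crosses these closed orbits. If only some tori are collapsed, we have a {\em blow up} of a one prong pseudo-Anosov flow.

\subsection{Volume preserving flows and cones}

Fix a volume form $\vol$. Let $V=\{r\le r_0\}$ be a solid torus or a boundary collar with coordinates $(r,\varphi,s)$, where $\varphi,s\in\R/\Z$. Let $Z=\partial_s+\omega\partial_\varphi$ with $\omega$ constant. Write the standard volume form of $V$ as $J\,\vol$, with $J>0$. Let $\rho(r)$ be a bump function which is positive exactly for $r<r_0$. Then $X_V=\rho JZ$, extended by zero, preserves $\vol$. We call it a {\em tube field}.

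A smooth vector field is {\em admissible} if it is positively transverse to $\cF$, preserves a volume form, and near each boundary torus is a positive multiple of some $\partial_s+\omega\partial_\varphi$ with $\omega$ irrational. Taut foliations have admissible fields, by Sullivan's argument \cite{Su,Ka-Ro}. Take tube fields in thin collars of the boundary, with $\partial_s$ positively transverse to $\cF$ and $\omega$ small and irrational. Then add finitely many tube fields around closed transversals, so that the sum is nowhere zero.

Given an admissible $X$ and a small $\eta>0$, let $C_\eta$ be the field of open convex cones of vectors making an angle less than $\eta$ with $X$. A {\em $C_\eta$-arc} is a smooth arc whose tangent vectors lie in $C_\eta$. Corners between such arcs can be rounded.

\begin{lemma}\label{lem.connect}
Any two points of $\mathrm{int}\,P$ are joined by a $C_\eta$-arc in $\mathrm{int}\,P$.
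\end{lemma}

\begin{proof}
Let $I$ be the set of endpoints of such arcs starting at a given point, and $\overline I$ its closure in $\mathrm{int}\,P$. Since the cones are open, $I$ is open and the time one map of $X$ satisfies $X_1(\overline I)\subset I$. This map preserves a finite volume, so the closed set $X_1(\overline I)$ is dense in $I$. Hence $\overline I=X_1(\overline I)\subset I$, and $I=\mathrm{int}\,P$.
\end{proof}

\section{Transverse flows with Birkhoff sections}

\begin{proposition}\label{prop.section}
Let $X$ be admissible and $\eta>0$. There are a link $L\subset\mathrm{int}\,P$ and a smooth vector field $Y$ with values in $C_\eta$, positively transverse to $\cF$ and tangent to $L$, with the following property. Let $N$ be obtained from $P$ by replacing $L$ with its bundle of normal directions. Then $Y$ extends to $N$ and has there a connected cross section $\Sigma$, with at least two boundary components, whose return map $f$ satisfies:
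\begin{itemize}
\item[(a)] $f$ preserves orientation and a finite measure of full support;
\item[(b)] the closure of each orbit in $\partial\Sigma$ is a union of components of $\partial\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
Surfaces transverse to $X$ are cooriented by $X$.

\smallskip\noindent
{\em Step 1: a surface meeting all orbits.} In each boundary collar take a thin annulus in $\{s=0\}$. Cover the rest of $P$ by flow boxes over small transverse discs. Make the discs disjoint from each other and from the annuli, by subdividing them and sliding them along the flow. We get a compact embedded surface $S_0$, transverse to $X$, which every orbit crosses away from the circles of $\partial S_0-\partial P$.

Add a small collar to each of these circles to get $S_0'$. Choose $h>0$ so that the flow embeds $S_0'\times[-h,h]$, with $X=\partial_t$. Decrease $\eta$ so that $C=C_\eta$ is positively transverse to $\cF$. By compactness we may also assume that there is $\ell$ such that every $C$-arc of length $\ell$ meets $S_0$.

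\smallskip\noindent
{\em Step 2: zigzags.} Identify each added collar with $\{1/2\le|w|\le1\}\subset\mathbb C$, with the inner circle in $S_0$. Consider the skew polygon with straight sides and vertices
$$(w,t)=\big(e^{\pi ij/m},\,(-1)^jh/2\big),\qquad j\in\Z/2m.$$
For $m$ large its sides, oriented upwards, are $C$-arcs. It projects to a convex polygon. Hence it is the outer boundary of the graph of a smooth function $t=u(w)$, with $|u|<h$, which vanishes near $|w|=1/2$ and is affine near each vertex. Adding these graphs to $S_0$ gives an embedded surface with corners $S_1$, transverse to $X$. Choose a thinner cone field $C'\subset C$ around $X$ which is positively transverse to $S_1$.

\smallskip\noindent
{\em Step 3: bands.} Pair each top vertex $p$ with a bottom vertex $q$. At each vertex, the sum of the upward unit vectors of the two sides lies in $C$ and is tangent to $S_1$. It points out of $S_1$ at $p$ and into $S_1$ at $q$. Join $p$ to $q$ by a $C$-arc $\Gamma$ as follows. It starts and ends with short straight segments in these directions. Next to these segments it turns into $C'$ without touching $S_1$. In between it is a $C'$-arc given by Lemma \ref{lem.connect}. So the interior of $\Gamma$ crosses $S_1$ only positively.

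By general position the arcs $\Gamma$ are embedded, disjoint, nowhere tangent to $X$, and meet $\partial S_1$ only at their ends. Thicken each $\Gamma$ to a thin band, in a direction independent of $\Gamma'$ and $X$ which near the ends lies in the plane of the corner. The band is transverse to $X$. Its sides are $C$-arcs which cross $S_1$ positively. Attach the bands to $S_1$ and round the corners.

The result is a compact immersed surface $S\supset S_0$ transverse to $X$. Its boundary in $\mathrm{int}\,P$ is an embedded link $L$. With the upward orientation, $L$ consists of closed $C$-curves, and it crosses the other sheets of $S$ positively. The boundary orientation from $S$ agrees with the upward one on exactly one side of each band. So $L$ has at least two components.

\smallskip\noindent
{\em Step 4: vortices.} Around each component of $L$ choose coordinates $(r,\varphi,s)$ such that $\partial_s\in C$, the sheet of $S$ bounded by the component is $\{\varphi=0\}$, and $\partial_\varphi$ points to the positive side of this sheet. Fix an irrational $\omega>0$. In a thin enough tube $V=\{r\le r_0\}$, the field $Z=\partial_s+\omega\partial_\varphi$ lies in $C$ and is positively transverse to all sheets of $S-L$.

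As $H^2(V)=0$, we have $i_X\vol=d\beta$ in $V$. Let $\chi$ be a function equal to $1$ for $r\le r_0/3$ and to $0$ for $r\ge2r_0/3$. Define $X'$ by $i_{X'}\vol=i_X\vol-d(\chi\beta)$, and set
$$Y=X'+\kappa X_V,\qquad\kappa>0.$$
This field preserves $\vol$. It equals $\kappa X_V$ for $r\le r_0/3$ and $X+\kappa X_V$ for $r\ge2r_0/3$. On the compact region in between $X_V$ does not vanish, and the direction of $Y$ tends to that of $Z$ as $\kappa\to\infty$. So for large $\kappa$ the field $Y$ lies in $C$ and is positively transverse to $S-L$. Do this at every component of $L$.

\smallskip\noindent
{\em Step 5: the section.} The field $Y$ extends smoothly to $N$. On every torus of $\partial N$ its orbits are those of an irrational linear flow. The surface $S$ lifts to a properly immersed surface $\widehat S\subset N$ which is positively transverse to $Y$, including along $\partial N$. By Step 1 every orbit meets $\widehat S$ in bounded time.

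We finish as in \cite{Sc,Fr1}. Thickening $\widehat S$ along the flow gives a closed $1$-form $\xi$ dual to $\widehat S$. It has integral periods, $\xi(Y)\ge0$, and its integral along every orbit segment of some fixed time $T$ is positive. The average $\frac1T\int_0^TY_t^*\xi\,dt$ is cohomologous to $\xi$ and is positive on $Y$. It therefore defines a fibration of $N$ over the circle, transverse to $Y$. Let $\Sigma$ be a component of a fiber. It meets every orbit, hence every boundary torus. The form $i_Y\vol$ gives (a), and the minimality of the flow in the boundary tori gives (b).
\end{proof}

\section{Approximation by pseudo-Anosov homeomorphisms}

In this section we prove the main ingredient.

\begin{proposition}\label{prop.approx}
Let $\Sigma$ be a compact, connected, oriented surface with at least two boundary components. Let $f$ be a homeomorphism satisfying (a) and (b) of Proposition \ref{prop.section}. Then $f$ is a uniform limit of homeomorphisms $\psi$, each pseudo-Anosov relative to a single periodic orbit $A=\{y_i:i\in\Z/2m\}$, where $\psi(y_i)=y_{i+1}$. Moreover $\max_id(y_i,y_{i+m})$ tends to $0$, and the number of separatrices at each boundary circle tends to infinity.
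\end{proposition}

The construction depends on a parameter $\eps>0$. The words {\em small} and {\em near} refer to bounds which depend only on $f$, on a fixed metric and on $\eps$, and which tend to $0$ with $\eps$.

\subsection{A dense orbit and a net of small curves}

Creating a dense periodic orbit by a small perturbation is an idea going back to Oxtoby and Ulam \cite{Ox-Ul}. We adapt the orbit to a system of curves.

\begin{lemma}\label{lem.net}
There are a set $A=\{y_i:i\in\Z/2m\}$ of distinct interior points, with $y_i$ near $y_{i+m}$, a homeomorphism $f_1$ near $f$ with $f_1(y_i)=y_{i+1}$, and multicurves $a,b$ in $\Sigma-A$ such that:
\begin{itemize}
\item[(i)] the components of $a$ bound disjoint small discs, each containing at least two points of $A$, and the same holds for $b$;
\item[(ii)] each complementary region of $a\cup b$ is either a small disc containing at most one point of $A$, or a collar of a boundary circle which misses $A$ and is fibered by small arcs;
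\item[(iii)] $a$ and $b$ are in minimal position in $\Sigma-A$ and fill it.
\end{itemize}
\end{lemma}

\begin{proof}
Remove a collar of width $\eps$ from $\Sigma$. Triangulate the rest with mesh less than $\eps$, so that each vertex lies in at least two triangles. Take disjoint small discs $D_v$ around the vertices. Inside each triangle $t$ take a disc $D_t$ which overlaps each of the three adjacent discs $D_v$ in a bigon. Let $a=\bigcup\partial D_v$ and $b=\bigcup\partial D_t$. The complementary regions are small discs and collars as in (ii), and the only bigons are the overlaps.

By (a) every point is nonwandering, and $\Sigma$ is connected. So there is a closed $\eps$-pseudo-orbit $x_1,\dots,x_m$ with at least two points inside each triangle. Go around it twice. Assign each index $i\in\Z/2m$ to a triangle nearest to $x_i$. Each triangle $t$ receives $n_t\ge4$ indices.

At one corner of $t$, let $D_t$ enter $D_v$ with $k$ parallel fingers instead of one. This corner now has $2k-1$ bigons, so $t$ has $2k+1$. Choose $k$ so that $n_t$ is $2k+1$ or $2k+2$. Put one point in each bigon, and in the second case one more in the central region $D_t-\bigcup D_v$. Label these points $y_i$ with the indices assigned to $t$. Then (i) and (ii) hold, and (iii) follows since every bigon contains a point of $A$.

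Finally $y_i$ is near $x_i$, so $f(y_i)$ is near $y_{i+1}$. In dimension at least two, any list of distinct points can be sent to any nearby list of distinct points by a homeomorphism near the identity, with a bound independent of the number of points \cite[Lemma 13]{Ni-Sh}. Composing $f$ with such a map gives $f_1$.
\end{proof}

\subsection{Twisting}

Let $T_a$ be the product of the positive Dehn twists along the components of $a$, and similarly $T_b$. Obtaining pseudo-Anosov maps from such twists goes back to Thurston, Penner and Fathi \cite{Th1,Pe,Fat}. We need in addition some control of the flat structure. Two curves {\em cross} if their geometric intersection number in $\Sigma-A$ is positive.

\begin{lemma}\label{lem.twist}
There are $p,q,n>0$ such that $g=T_a^nT_b^pf_1T_a^qT_b^n$ is isotopic relative to $A$ to a pseudo-Anosov homeomorphism, in whose flat structure every component of $a$ and of $b$ is homotopic to a nonsingular closed geodesic.
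\end{lemma}

\begin{proof}
The letters $\alpha,\beta$ denote components of $a,b$ respectively. Since $a$ and $b$ fill, every $\alpha$ crosses $b$ and every $\beta$ crosses $a$. For curves $x,y$ we have \cite[Proposition 3.4]{Fa-Ma}
\begin{equation}\label{eq.twist}
\Big|\,i(T_a^kx,y)-|k|\sum_\alpha i(x,\alpha)\,i(\alpha,y)\Big|\ \le\ i(x,y),
\end{equation}
and likewise for $b$. So $i(T_a^kx,y)$ tends to infinity with $|k|$ if some $\alpha$ crosses both curves. Otherwise it does not depend on $k$.

\smallskip\noindent
{\em Choice of $p$ and $q$.} Any essential curve $x$ either crosses $b$, or crosses $a$ and is fixed by $T_b$. In both cases $T_b^px$ crosses $a$ for large $p$. Choose $p$ so that this holds for all components of $f_1(b)$, and put $h=T_b^pf_1T_a^q$. By the remark above, for large $q$ every $h(\beta)$ still crosses $a$. By the symmetric argument, for large $q$ every $h^{-1}(\alpha)$ crosses $b$. Fix such a $q$. Now $g=T_a^nhT_b^n$, and $n$ will be large.

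\smallskip\noindent
{\em The class of $g$ is pseudo-Anosov.} Suppose that an essential curve is periodic, and let $z$ be the formal sum of its orbit. Then $T_a^{-n}z=hT_b^nz$. By \eqref{eq.twist},
\begin{align*}
i(z,b)&=i(T_a^{-n}z,hb)\ \ge\ n\,i(z,a)-i(z,hb),\\
i(z,a)&=i(T_b^nz,h^{-1}a)\ \ge\ n\,i(z,b)-i(z,h^{-1}a).
\end{align*}
Since $a$ and $b$ fill, $i(z,a)+i(z,b)$ is positive, and $i(z,hb)+i(z,h^{-1}a)$ is at most a constant multiple of it. The constant does not depend on $z$ or $n$. Adding the two inequalities gives a contradiction for large $n$.

\smallskip\noindent
{\em The invariant laminations twist around $a$ and $b$.} For multicurves or laminations $x,y$ crossing a curve $\gamma$, let $d_\gamma(x,y)$ be the diameter of their projections to the annular complex of $\gamma$ \cite{Mas-Mi}. It is equivariant and satisfies the triangle inequality. There is a constant $B$ with the following two properties. First, $d_\alpha(x,T_a^kx)\ge|k|-B$, and likewise for $b$ \cite[Section 2.4]{Mas-Mi}. Second, if $\gamma$ crosses $\delta$ and $d_\gamma(x,\delta)\ge B$, then $x$ crosses $\delta$ and $d_\delta(x,\gamma)\le B$. This is Behrstock's inequality \cite{Be}. Below, $O(1)$ is independent of $n$.

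Consider the sets of multicurves
$$\cX=\{x:\ d_\alpha(x,b)\ge n/2\ \text{for all }\alpha\},\qquad
\cX'=\{x:\ d_\beta(x,a)\ge n/2\ \text{for all }\beta\}.$$
They contain $T_a^nb$ and $T_b^na$ respectively. By Behrstock's inequality, $d_\beta(x,a)=O(1)$ for $x\in\cX$ and all $\beta$. Similarly $d_\alpha(x,b)=O(1)$ for $x\in\cX'$ and all $\alpha$.

Let $x\in\cX$ and $y=hT_b^nx$. Then $d_{h\beta}(y,ha)\ge n-O(1)$ for all $\beta$. Since $a$ crosses $h\beta$, also $d_{h\beta}(y,a)\ge n-O(1)$. Every $\alpha$ crosses some $h\beta$, so Behrstock's inequality gives $d_\alpha(y,h\beta)=O(1)$, and hence $d_\alpha(y,b)=O(1)$. Therefore $d_\alpha(T_a^ny,b)\ge n-O(1)$. This shows that $g\cX\subset\cX$. In the same way $g^{-1}\cX'\subset\cX'$.

Let $\Lambda^+,\Lambda^-$ be the attracting and repelling laminations of $g$. Their leaves are limits of the multicurves $g^kx$, with $x\in\cX$, and $g^{-k}x$, with $x\in\cX'$, respectively. It follows that
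$$d_\gamma(\Lambda^+,\Lambda^-)\ \ge\ n/2-O(1)\qquad\text{for every component $\gamma$ of $a$ or $b$.}$$

\smallskip\noindent
{\em Closed geodesics.} It is known that large twisting produces a flat cylinder \cite{Ra,Mi-Ta}, and we recall why. Regard $\gamma$ as a deck transformation of the universal cover of $\mathrm{int}\,\Sigma-A$. Take nonsingular leaves $l,l'$ of the two invariant foliations which separate its fixed points. Then $l$ crosses many consecutive translates $\gamma^jl'$. After translating $l'$, each of $l,\gamma l$ crosses each of $l',\gamma l'$. These four leaves bound a quadrilateral with right angles. By Gauss-Bonnet it is a Euclidean rectangle. The corner $l\cap l'$ is sent by $\gamma$ to the opposite corner, and $\gamma$ preserves slopes. So the translates of the diagonal between these corners form a straight line, which projects to the required geodesic.
\end{proof}

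\subsection{The pseudo-Anosov representative is near $f$}

\begin{proof}[Proof of Proposition \ref{prop.approx}]
Support the twists inside the discs of Lemma \ref{lem.net}. Then all powers of $T_a$ and $T_b$ are near the identity, so $g$ is near $f$. Also $g=f_1$ on $A$. Let $\psi$ be the pseudo-Anosov representative of $g$ relative to $A$.

By Gauss-Bonnet, nonsingular closed geodesics form no monogons or bigons in $\Sigma-A$. So the geodesics of Lemma \ref{lem.twist} are two multicurves in minimal position, and the pair is ambient isotopic to $(a,b)$ relative to $A$ \cite[Lemma 2.9]{Fa-Ma}. After conjugating $\psi$ we may assume that $a$ and $b$ are themselves geodesic.

We work in the universal cover $\wS$ of $\Sigma$. It is a noncompact planar surface, and the collars of Lemma \ref{lem.net} lift to strips. Choose a lift $\wf$ of $f$, the lift $\wg$ near it, and the lift $\wpsi$ given by the isotopy from $g$ to $\psi$. A {\em circle} is a lift of a component of $a$ or $b$. A {\em ray} is a lift of a separatrix, cut at the first point where it meets a circle. A ray $r$ crosses a strip, and we call its outer endpoint $e(r)$.

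\smallskip\noindent
{\bf Claim 1.} {\em If $\gamma,\gamma'$ are circles and $\wpsi(\gamma)$ meets $\gamma'$, then $\gamma'$ is near $\wf(\gamma)$.}

Let $D,D'$ be the discs they bound, and suppose that $\wg(D)$ and $D'$ are disjoint. These discs contain disjoint nonempty sets of lifts of points of $A$. So in the complement of the lift of $A$, the curves $\wpsi(\gamma)$ and $\gamma'$ are not isotopic and can be made disjoint. Both are nonsingular closed geodesics, because $\psi$ is affine. Hence they are disjoint, a contradiction. So $D'$ meets $\wg(D)$.

\smallskip\noindent
{\bf Claim 2.} {\em If $\wpsi^{\pm1}(\gamma)$ meets a ray $r$, then $e(r)$ is near $\wf^{\pm1}(\gamma)$.}

If they meet at $e(r)$, apply Claim 1. Otherwise they meet inside the strip $R$ containing $r$. The curve $\wpsi^{\pm1}(\gamma)$ encloses lifts of points of $A$, so it leaves $R$. Hence the meeting point lies on a straight chord of $R$ with both ends on the outer boundary. By Claim 1 both ends are near $\wf^{\pm1}(\gamma)$. The chord cuts off a disc from $R$. Since $R$ is fibered by small arcs, this disc meets the outer boundary in a small arc.

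The ray $r$ starts outside this disc and crosses the chord. It cannot cross again, since $R$ is simply connected and has no cone angle less than $2\pi$. So $e(r)$ lies in the small arc.

\smallskip\noindent
{\bf Claim 3.} {\em Let $r$ be a ray, and $r'$ the ray which shares an initial segment with $\wpsi(r)$. Then $e(r')$ is near $\wf(e(r))$.}

If $\wpsi(r)\subset r'$, then $r'$ meets the image of a circle through $e(r)$. If $r'\subset\wpsi(r)$, then $r$ meets the preimage of a circle through $e(r')$. In both cases Claim 2 applies.

\smallskip
Project the points $e(r)$ to $\partial\Sigma$ along the small arcs fibering the collars. By Claim 3, the projections for $r,r',r'',\dots$ form a pseudo-orbit of $f$ with small jumps. By (b) and compactness, such a pseudo-orbit passes near every point of the boundary circle where it starts. So consecutive points $e(r)$ are near each other, and in particular each boundary circle has many separatrices.

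Conjugate $\psi$ by a homeomorphism supported in the collars, and fixing their outer boundaries, which takes each ray to the small arc ending at $e(r)$. The three claims are not affected. Now the circles and the rays, which we call {\em edges}, are all small, and they cut $\wS$ into small cells.

Let $x$ be an edge. Every edge which meets $\wpsi(x)$ is near $\wf(x)$. This is Claim 1 for two circles and Claim 2 for a circle and a ray, in either order. For two rays it is Claim 3, since distinct separatrices are disjoint. The set $\wpsi(x)$ is connected and meets some edge. So it meets the frontier of every cell which it enters. Hence all of $\wpsi(x)$ is near $\wf(x)$.

Finally let $E$ be a closed cell. By the above, the frontier of the compact set $\wpsi(E)$ lies in a small disc or half disc near $\wf(E)$. The complement of that disc in $\wS$ is connected and unbounded, so it misses $\wpsi(E)$. Thus $\wpsi$ is near $\wf$ everywhere. Let $\eps$ tend to $0$.
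\end{proof}

\section{One prong pseudo-Anosov flows transverse to taut foliations}

Since admissible fields exist, the Main theorem follows from the next statement.

\begin{theorem}\label{thm.precise}
Let $X$ be admissible for $\cF$ and let $\eps>0$. There is a flow $\Phi$ in $P$, transverse to $\cF$, which is a blow up of a one prong pseudo-Anosov flow and has dense regular periodic orbits. It has a closed orbit $K\subset\mathrm{int}\,P$ such that:
\begin{enumerate}
\item no orbit of the blown down flow other than $K$ has one prong;
\item $K$ is zero in $H_1(P;\Z/2)$;
\item in the universal cover, the $\Phi$-orbit of any point $x$ passes within $\eps$ of $X_t(x)$ for every $|t|\le1/\eps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop.section}, with $\eta$ so small that the flow of $Y$ satisfies (3) with error $\eps/2$. Write $N=\Sigma\times[0,1]/(x,1)\sim(f(x),0)$, where the orbits of $Y$ are the vertical lines. The local transverse coordinates $\tau$ of $\cF$ pull back to continuous functions on $N$ which strictly increase along these lines. On the tori over $L$ their level sets are the meridians $\{s=\text{const}\}$.

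\smallskip\noindent
{\em Changing the return map.} Fix three disjoint closed intervals $I_1<I_2<I_3$ in $(0,1)$. Let $U\subset\Sigma$ be a disc or half disc of small enough diameter. For each $j$, the set $U\times I_j$ contains a box $U\times[\tau_0,\tau_1]$ in which the vertical lines are orbits of $Y$ and the second coordinate is $\tau$. By compactness, one bound on the diameter works for all $U$.

Using neighborhoods of the vertices, edges and faces of a fine triangulation, cover $\Sigma$ by the interiors of three sets $W_1,W_2,W_3$. Each $W_j$ is a finite disjoint union of discs and half discs as above. By the fragmentation theorem of Edwards and Kirby \cite[Theorem 5.1 and proof of Corollary 1.3]{Ed-Ki}, any homeomorphism $k$ close enough to the identity is a product $k_3k_2k_1$, with $k_j$ supported in $W_j$, and with $k_j$ tending to the identity as $k$ does.

Only now choose $\psi$ by Proposition \ref{prop.approx}, very close to $f$, and apply this to $k=f^{-1}\psi$. On each component $U$ of $W_j$ the Alexander trick gives a small isotopy $k_j^\tau$, for $\tau\in[\tau_0,\tau_1]$, from the identity to $k_j$. In the box over $U$ in $\Sigma\times I_j$, replace the vertical lines by the arcs
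$$\tau\longmapsto(k_j^\tau(u),\tau),\qquad u\in U.$$
The boxes are disjoint, so this defines a flow $\Phi_N$ in $N$. The coordinates $\tau$ still increase strictly along its orbits. It has $\Sigma\times\{0\}$ as a cross section, with return map $fk_3k_2k_1=\psi$. So $\Phi_N$ is a suspension of $\psi$, and its regular periodic orbits are dense.

\smallskip\noindent
{\em Blowing down.} Near a component of $L$, the leaves of $\cF$ are discs which define a circle valued function, increasing along orbits. Use this function as the time parameter near the corresponding torus of $\partial N$. Then $\Phi_N$ permutes the meridians. It descends to a flow $\Phi$ in $P$ which has $L$ as a union of closed orbits and is transverse to $\cF$. This is Fried's blow down along the meridians. In the tori of $\partial P$ we blow down along the boundary circles of the fibers of the suspension.

\smallskip\noindent
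{\em Counting prongs.} Let $K$ be the orbit through $A$. The other orbits in $\mathrm{int}\,N$ have at least two prongs. The orbits coming from $\partial P$ have one prong for each separatrix at a boundary circle of $\Sigma$, so they have many.

Consider a torus over $L$, and a closed orbit in it coming from a separatrix. Suppose that this orbit meets $\Sigma$ in $j$ points. The coordinate $s$ increases along it, and outside $\Sigma\times(I_1\cup I_2\cup I_3)$ it follows $Y$. So between consecutive returns $s$ increases by at least some $c>0$ which does not depend on $\psi$. The orbit therefore crosses each meridian at least $cj$ times. By (b), $f$ has no periodic points in $\partial\Sigma$, so $j\to\infty$ as $\psi\to f$. Hence for $\psi$ close to $f$ every component of $L$ has at least two prongs. This proves (1).

As $\psi\to f$, the orbits of $\Phi_N$ converge uniformly to those of $Y$ over any bounded number of returns. This gives (3). It also shows that the arc of $K$ from $y_i$ to $y_{i+1}$ is close to the arc from $y_{i+m}$ to $y_{i+m+1}$, for every $i$. So $K$ is homotopic to the square of a loop, which gives (2).
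\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.cover}]
By (2) there is a double cover of $M$ branched over $K$. As $K$ is an orbit of $\Phi$ and is transverse to $\cF$, both the flow and the foliation lift, and the lifts are transverse. The number of prongs doubles at $K$ and is unchanged elsewhere. So by (1) there are no one prongs in the cover.
\end{proof}

\subsection{Regulating flows}

\begin{proof}[Proof of Corollary \ref{cor.regul}]
For atoroidal pieces this is \cite[Theorem 1.1]{Fe4}, or \cite{Cal1,Fe2} if the decomposition is trivial. Let $P$ be a Seifert piece. We may assume that $\cF$ is transverse to the Seifert fibers; see \cite{Br} and \cite[Theorem 4.6]{Fe4}. The fibers are then the orbits of a volume preserving circle action of period one, generated by a field $R$. Its lifted time one map is a central deck transformation $h$, which acts on the leaf space $\R$ with $h(\lambda)>\lambda$ for all $\lambda$.

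In the boundary collars choose coordinates with $R=\partial_s$ and standard volume. Let $X=R+\delta\rho(r)\partial_\varphi$, where $\rho$ is a bump function equal to $1$ near $\partial P$ and $\delta$ is small and irrational. This field is admissible. By Theorem \ref{thm.precise}, we can choose $\Phi$ so that the lifted orbit of any $x$ passes as close as we wish to $h^2(x)$ and to $h^{-2}(x)$.

By compactness, all points close enough to $h^2(x)$ lie on leaves above the leaf of $h(x)$. Iterating, the orbit of $x$ meets leaves above that of $h^k(x)$ for every $k>0$. In the same way it meets leaves below that of $h^{-k}(x)$. So it meets every leaf.
\end{proof}

\section{A foliation which forces a one prong}

We now prove Theorem \ref{thm.sharp}.

\subsection{The manifold}

Let $D=\{(x,y):|xy|\le1,\ |x^2-y^2|\le1\}$ and $V=D\times S^1$, with coordinate $\theta\in\R/\Z$ in the circle. Call $x^2-y^2$ the {\em height}. The set $\{|xy|=1\}\subset V$ consists of four annuli, along which the height runs from $-1$ to $1$. Let $Q$ be a sphere with four holes. Glue $Q\times[-1,1]$ to these annuli, respecting height, so that the result $W$ is orientable.

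The boundary of $W$ consists of two incompressible surfaces $R_\pm$ of genus two, at heights $\pm1$. Each meets $V$ in two annuli. Their cores $c_\pm^1,c_\pm^2$, oriented by $\theta$, have connected complement in $R_\pm$. Along the four oriented boundary circles of $Q$ the periods of $d\theta$ are $1,-1,1,-1$. So $d\theta$ extends to an integral class $u\in H^1(W)$.

Orient $R_\pm$ using the direction of increasing height. There is an orientation preserving diffeomorphism $\sigma:R_+\to R_-$ with $\sigma(c_+^i)=c_-^i$ as oriented curves. Since $u(c_+^i)=1$, after composing with twists along the $c_+^i$ we may assume that $\sigma^*u=u$. Take two copies $W_1,W_2$ of $W$, and glue them as follows.
\begin{itemize}
\item Glue $R_+(W_1)$ to $R_-(W_2)$ by $\sigma\tau$, where $\tau$ is a twist along a separating curve which misses $c_+^1$ and crosses $c_+^2$. Call this surface $S$.
\item Glue $R_+(W_2)$ to $R_-(W_1)$ by $\sigma\tau'$, where $\tau'$ is a high power of a pseudo-Anosov map acting trivially on homology \cite{Th1}. Call this surface $S'$.
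\end{itemize}
The result $M$ is closed, orientable and irreducible, and $u$ extends to $M$. In $S$ the curve $c_+^1$ is identified with $c_-^1$, while $c_+^2$ is isotopic to neither $c_-^i$. In $S'$ the multicurves $c_+=c_+^1\cup c_+^2$ and $c_-=c_-^1\cup c_-^2$ fill.

We check that $M$ is atoroidal. The manifold $W$ is a book of $I$-bundles with hyperbolic page. It contains no incompressible torus, and every essential annulus is isotopic into $V$ or to a vertical annulus in $Q\times[-1,1]$; see \cite{Jo}. So the boundary of such an annulus can be made disjoint from $c_\pm$. If it lies entirely in $R_+$ it is isotopic to $c_+$, and similarly for $R_-$.

An incompressible torus in $M$ can be isotoped to a union of such annuli. It misses $S'$, because $c_+$ and $c_-$ fill $S'$. So its annuli in $W_1$ are bounded by $c_+$, and those in $W_2$ by $c_-$. This is impossible, since $c_+^2$ is isotopic in $S$ to neither $c_-^i$. By Thurston's hyperbolization theorem for Haken manifolds, $M$ is hyperbolic.

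\subsection{The foliation}

The rescaled heights define a smooth map $H:M\to\R/2\pi\Z$, with $S'=H^{-1}(0)$ and $S=H^{-1}(\pi)$. Its only critical points form the cores of the two copies of $V$. Represent $u$ by a closed form $\omega$ equal to $d\theta$ near these cores. For large $k$ the form
$$\sin^2(H)\,\omega+k\,dH$$
is nowhere zero. It is integrable, so it defines a foliation $\cF$. The surfaces $S$ and $S'$ are leaves. In the interior of each $W_i$ the foliation is the fibration given by the closed form $\omega-k\,d(\cot H)$, and its leaves accumulate on $S\cup S'$. A fixed loop along which $dH>0$ is transverse to $\cF$ for large $k$. It meets every leaf, so $\cF$ is taut.

Let $g\in\pi_1(M)$ represent $c_+^1\subset S$. We claim that
\begin{equation}\label{eq.negative}
\text{no positive closed transversal is freely homotopic to a negative power of $g$.}
\end{equation}
Such a curve has zero algebraic intersection with $S$ and with $S'$, so it misses both. Then the closed form above has positive integral along it, which means that $u$ is positive on it. But $u(g)=1$.

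Let $\lambda$ be the lift of $S$ which contains the $g$-invariant lift of $c_+^1$. Let $\widetilde W_1,\widetilde W_2$ be the adjacent lifts of $W_1,W_2$, on its negative and positive sides. The curve $c_+^2$ is homotopic to $c_+^1$ in $W_1$ but not in $R_+$. So $\widetilde W_1$ has a second $g$-invariant boundary plane $\lambda_1$ over $R_+$. Likewise $\widetilde W_2$ has a second $g$-invariant boundary plane $\lambda_2$ over $R_-$. Each of these planes separates $\widetilde M$, and a positive transversal crosses it in one direction only. Hence:
\begin{equation}\label{eq.sides}
\begin{array}{l}
\text{a transversal meeting $\lambda_1$ stays on the negative side of $\lambda$,}\\
\text{a transversal meeting $\lambda_2$ stays on the positive side of $\lambda$.}
\end{array}
\end{equation}

\subsection{There is no transverse pseudo-Anosov flow}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
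Suppose that $\cF$ is transverse to a pseudo-Anosov flow without one prongs. The orbit space $\cO$ of the lifted flow is a plane. We use three standard facts.
\begin{itemize}
\item The set $\Omega(\mu)\subset\cO$ of orbits meeting a lifted leaf $\mu$ is open and connected. Each component of its frontier is a properly embedded line in a stable or unstable leaf \cite[Section 4]{Fe3}.
\item A stable or unstable leaf invariant under $g$ contains a fixed point of $g$.
\item If $g$ fixes two points of $\cO$, they are joined by a chain of lozenges. A power of $g$ then translates the orbits at the two corners of a lozenge in opposite directions \cite{Fe1}.
\end{itemize}
By the last fact and \eqref{eq.negative}, $g$ fixes at most one point of $\cO$.

By \eqref{eq.sides}, the $g$-invariant sets $\Omega(\lambda)$ and $\Omega(\lambda_2)$ are disjoint. The frontier line of $\Omega(\lambda_2)$ which separates them is $g$-invariant. So $g$ fixes exactly one point $p\in\cO$. The orbit $p$ does not meet a $g$-invariant lifted leaf, for it would then meet it twice. By periodicity it stays a definite distance from $\lambda$.

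Suppose that $p$ is on the negative side of $\lambda$. The component of $\cO-\Omega(\lambda_2)$ containing $p$ is $g$-invariant, and so is its frontier line $l$. Hence $l$ lies in the stable or unstable leaf of $p$. An orbit in $l$ is asymptotic to $p$ in one direction, so it enters the negative side of $\lambda$. Then so do all nearby orbits, and some of these meet $\lambda_2$. This contradicts \eqref{eq.sides}. If $p$ is on the positive side of $\lambda$, the same argument applies with $\lambda_1$.
\end{proof}

For this foliation, therefore, the flow of the Main theorem has exactly one one prong orbit, and no transverse one prong pseudo-Anosov flow has fewer.

\begin{thebibliography}{Mas-Mi}

\bibitem[Ba-Fe]{Ba-Fe} T. Barbot and S. Fenley, {\em Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. {\bf 17} (2013) 1877--1954.

\bibitem[Be]{Be} J. Behrstock, {\em Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. {\bf 10} (2006) 1523--1578.

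\bibitem[Br]{Br} M. Brittenham, {\em Essential laminations in Seifert-fibered spaces}, Topology {\bf 32} (1993) 61--85.

\bibitem[Cal1]{Cal1} D. Calegari, {\em The geometry of $\R$-covered foliations}, Geom. Topol. {\bf 4} (2000) 457--515.

\bibitem[Cal2]{Cal2} D. Calegari, {\em Foliations with one-sided branching}, Geom. Dedicata {\bf 96} (2003) 1--53.

\bibitem[Cal3]{Cal3} D. Calegari, {\em Promoting essential laminations}, Invent. Math. {\bf 166} (2006) 583--643.

\bibitem[Ed-Ki]{Ed-Ki} R. Edwards and R. Kirby, {\em Deformations of spaces of imbeddings}, Ann. of Math. {\bf 93} (1971) 63--88.

\bibitem[Fa-Ma]{Fa-Ma} B. Farb and D. Margalit, {\em A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[Fat]{Fat} A. Fathi, {\em Dehn twists and pseudo-Anosov diffeomorphisms}, Invent. Math. {\bf 87} (1987) 129--151.

\bibitem[Fe1]{Fe1} S. Fenley, {\em Foliations with good geometry}, J. Amer. Math. Soc. {\bf 12} (1999) 619--676.

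\bibitem[Fe2]{Fe2} S. Fenley, {\em Foliations, topology and geometry of $3$-manifolds: $\R$-covered foliations and transverse pseudo-Anosov flows}, Comment. Math. Helv. {\bf 77} (2002) 415--490.

\bibitem[Fe3]{Fe3} S. Fenley, {\em Geometry of foliations and flows I: Almost transverse pseudo-Anosov flows and asymptotic behavior of foliations}, J. Diff. Geom. {\bf 81} (2009) 1--89.

\bibitem[Fe4]{Fe4} S. Fenley, {\em $\R$-covered foliations and transverse pseudo-Anosov flows in atoroidal pieces}, arXiv:2101.10984.

\bibitem[Fr1]{Fr1} D. Fried, {\em The geometry of cross sections to flows}, Topology {\bf 21} (1982) 353--371.

\bibitem[Fr2]{Fr2} D. Fried, {\em Transitive Anosov flows and pseudo-Anosov maps}, Topology {\bf 22} (1983) 299--303.

\bibitem[Jo]{Jo} K. Johannson, {\em Homotopy equivalences of $3$-manifolds with boundaries}, Lecture Notes in Math. {\bf 761}, Springer, 1979.

\bibitem[Ka-Ro]{Ka-Ro} W. Kazez and R. Roberts, {\em Taut foliations}, arXiv:1605.02007.

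\bibitem[La-Ta]{La-Ta} M. Landry and S. Taylor, {\em The Transverse Finiteness Conjecture for pseudo-Anosov flows via universal circles}, arXiv:2611.33320.

\bibitem[Ma-Zu]{Ma-Zu} T. Massoni and J. Zung, {\em Ziggurats, taut foliations, and contact structures}, arXiv:2608.30031.

\bibitem[Mas-Mi]{Mas-Mi} H. Masur and Y. Minsky, {\em Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. {\bf 10} (2000) 902--974.

\bibitem[Mi-Ta]{Mi-Ta} Y. Minsky and S. Taylor, {\em Fibered faces, veering triangulations, and the arc complex}, Geom. Funct. Anal. {\bf 27} (2017) 1450--1496.

\bibitem[Mos1]{Mos1} L. Mosher, {\em Surfaces and branched surfaces transverse to pseudo-Anosov flows on $3$-manifolds}, J. Diff. Geom. {\bf 34} (1991) 1--36.

\bibitem[Mos2]{Mos2} L. Mosher, {\em Laminations and flows transverse to finite depth foliations}, preprint, 1996.

\bibitem[Ni-Sh]{Ni-Sh} Z. Nitecki and M. Shub, {\em Filtrations, decompositions, and explosions}, Amer. J. Math. {\bf 97} (1975) 1029--1047.

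\bibitem[Ox-Ul]{Ox-Ul} J. Oxtoby and S. Ulam, {\em Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. {\bf 42} (1941) 874--920.

\bibitem[Pe]{Pe} R. Penner, {\em A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. {\bf 310} (1988) 179--197.

\bibitem[Ra]{Ra} K. Rafi, {\em A characterization of short curves of a Teichm\"uller geodesic}, Geom. Topol. {\bf 9} (2005) 179--202.

\bibitem[Sc]{Sc} S. Schwartzman, {\em Asymptotic cycles}, Ann. of Math. {\bf 66} (1957) 270--284.

\bibitem[Su]{Su} D. Sullivan, {\em Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. {\bf 36} (1976) 225--255.

\bibitem[Th1]{Th1} W. Thurston, {\em On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. {\bf 19} (1988) 417--431.

\bibitem[Th2]{Th2} W. Thurston, {\em Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

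\bibitem[Zu]{Zu} J. Zung, {\em Veering triangulations and transverse foliations}, arXiv:2411.00227.

\end{thebibliography}
\end{document}
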